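# The number of junctions of a Geodesic Network

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of junctions of a stationary geodesic network in a closed Riemannian manifold is at most exponential in its length. The analogous estimate holds for networks with boundary in $\mathbb R^n$, where exponential growth does occur. This answers a question of Gromov. We also construct plane networks of multiplicity one with four boundary vertices and arbitrarily many junctions.

## 1 Introduction

The purpose of this article is to count the singular points of a stationary integral $1$-varifold. By a theorem of Allard and Almgren [AA], such a varifold in a closed manifold is a finite network of geodesic segments, balanced at every vertex. Their theorem gives no estimate for the number of junctions in terms of the mass.

We consider the following two questions. The terms are defined in section 2.

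**Question 1** (Gromov, see [Gr], [NP]): Is the number of junctions of a stationary network in a closed Riemannian manifold bounded in terms of its length? For a network with boundary in the plane, is it bounded in terms of the number of boundary vertices and their total imbalance?

**Question 2** (see [P2], [NP]): Are there plane networks of multiplicity one with four boundary vertices and arbitrarily many junctions?

As far as we know, Question 1 was open even for the plane and for the round $2$-sphere. Memarian [Me] obtained bounds for plane networks whose junctions all have degree three, or all have degree four. In their work on the $p$-widths, Chodosh and Mantoulidis [CM] treat a bound on the mass and a bound on the singular set as separate hypotheses.

As for Question 2, Parsch proved that a plane network of multiplicity one with three boundary vertices has at most one junction [P1]. He also found an irreducible example with four boundary vertices and sixteen junctions [P2]. Nabutovsky and Parsch [NP] constructed an infinite family with fourteen boundary vertices, for which multiplicity one was supported by numerical evidence.

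We answer both questions affirmatively. Write $N$ for the number of junctions, $L$ for the length, $b$ for the number of boundary vertices and $I$ for the total imbalance.

* In a closed manifold of any dimension, every stationary network satisfies $N\le Ce^{CL}$. In $\mathbb R^n$, every network satisfies $N\le C(1+b)e^{CI}$ (Theorem 5.2).
* There are plane networks of multiplicity one with $b=I=6j+2$ and $N\ge 2^j-1$. So the Euclidean estimate has the correct type of growth (Theorem 6.2).
* There are plane networks of multiplicity one with $b=4$ and $N$ arbitrarily large (Theorem 6.4).

As an application, the possible densities of stationary integral $2$-varifolds form a discrete set (Corollary 5.3).

A bound for a single junction appears in Aiex's computation of the first widths of the sphere [Ai]. There, Bézout's theorem and the Crofton formula bound the length of a curve of degree $d$ by $2\pi d$. In the other direction, monotonicity shows that a stationary network of mass less than $2\pi d$ has density less than $d$. Mass thus plays the part of a degree, and it controls the junctions one at a time. We use a local form of this density bound (Lemma 3.1) as one step in controlling all of them together.

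To see what can be expected, recall that a reduced plane curve of degree $d$ has $O(d^2)$ singular points. Networks satisfy a similar inequality, but each junction is weighted by the angles between its edges. This leaves out the junctions at which all edges are almost parallel. Near those, the network looks like the space-time diagram of finitely many particles whose collisions conserve momentum and energy. We show that such a system breaks up into non-interacting subsystems on a controlled number of time intervals.

Several ingredients have precedents. The weighted inequality uses Maxwell's reciprocal figures [Ma], and Serre [Se] proved a related weighted estimate for hard spheres. Uniform bounds for the number of collisions are due to Burago, Ferleger and Kononenko [BFK]; see [FKM] for point particles. Splitting a system of particles into clusters is also a known device, see [BD]. The doubling in our exponential example is in the spirit of Burago and Ivanov [BI]. We do not use these results in the proofs.

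The sections are arranged in the following way. Section 2 fixes notation. Section 3 proves the Bézout inequality. Section 4 treats almost parallel geodesics. Section 5 combines the two and proves the upper bounds. Section 6 contains the examples, and section 7 lists some open problems.

## 2 Preliminaries

Here $(M,g)$ is a smooth Riemannian manifold of dimension $n\ge2$.

### 2.1 Networks

**Definition 2.1.** A **geodesic network** $V$ is a finite family of embedded geodesic segments $\alpha_j$, called edges, with multiplicities $\theta_j\in\mathbb Z_{>0}$, such that distinct edges meet only at common endpoints. The endpoints are called vertices. At a vertex $p$ we put
$$\deg(p)=\sum\theta_j,\qquad \operatorname{imb}(p)=\sum\theta_j\dot\alpha_j(0),$$
where the sums run over the edges at $p$, parametrized by arc length from $p$.

A vertex is **balanced** if $\operatorname{imb}(p)=0$ and is a **boundary vertex** otherwise. A **junction** is a balanced vertex with at least three edges.

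We write $N(V)$ for the number of junctions and $b(V)$ for the number of boundary vertices. We put
$$L(V)=\sum_j\theta_j\operatorname{length}(\alpha_j),\qquad I(V)=\sum_p|\operatorname{imb}(p)|.$$
These numbers do not change when edges are subdivided. Any finite family of geodesic segments defines a network, by subdividing at intersections and adding multiplicities on overlaps.

We call $V$ **stationary** if $b(V)=0$. By [AA], the stationary integral $1$-varifolds in a closed manifold are exactly the stationary networks. Their singular points are the junctions.

Integration along the edges gives, for every smooth function $\varphi$,
$$\sum_j\theta_j\int_{\alpha_j}\operatorname{Hess}\varphi(\dot\alpha_j,\dot\alpha_j)=-\sum_p d\varphi(\operatorname{imb}(p)).\tag{2.1}$$

### 2.2 Small balls

Let $B=B(o,R)$ and $2B=B(o,2R)$. We identify them with Euclidean balls by normal coordinates at $o$. Let $A(x)$ be the positive square root of the matrix $g(x)$. The **state** of a unit tangent vector $w$ at $x$ is
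$$z=(x,u),\qquad u=A(x)w\in S^{n-1}\subset\mathbb R^n .$$

Given $p\in B$, define on $2B\setminus\{p\}$
$$r=d(p,\cdot),\qquad \omega=r^{-1}A(p)\exp_p^{-1},\qquad \nu=A\nabla r .$$
Let $w^\perp$ denote the component of $w$ orthogonal to $\nabla r$. We say that $B$ is **small** if $10R$ is less than the injectivity radius at every point of $2B$ and the following hold for all $p\in B$:

(a) on $2B$ we have $\frac12\le A\le2$, and the Riemannian and Euclidean distances differ by a factor of at most $2$;

(b) $\operatorname{Hess}r(w,w)\ge|w^\perp|^2/(2r)$ and $|d\omega(w)|\le2|w^\perp|/r$;

(c) $|d\nu|\le C/r$ and $|\nu(x)-\nu(y)|\le C\big(|x-y|+|\omega(x)-\omega(y)|\big)$.

Every point is the centre of a small ball. Indeed, (a) and (b) are the usual Jacobi field estimates, and (c) holds because $\nu$ is a smooth function of $(p,r,\omega)$ up to $r=0$. The unit ball of $\mathbb R^n$ is small.

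From now until the end of Proposition 5.1 we fix a small ball $B$. The letters $C,c$ denote positive constants that depend only on $B$ and $g$, and may change from line to line.

A **time function** is one of the $2n$ functions $t=\pm x^k$. Put $\kappa=1/(8\sqrt n)$. By (a), every unit vector $w$ satisfies $dt(w)\ge4\kappa$ for some time function, and $|dt(w)|\le 2$ for all of them.

## 3 The degree of a Geodesic Network

Let $V$ be a network contained in $B$. We show that
$$\Lambda=1+L(V)+I(V)$$
behaves like the degree of an algebraic curve. We begin with intersections with hyperplanes.

**Lemma 3.1.** *There is a constant $C_0$ such that, for every time function $t$ and almost every $s$,*
$$\sum_j\ \sum_{\alpha_j\cap\{t=s\}}\theta_j|dt(\dot\alpha_j)|\le C_0\Lambda .$$
*Moreover, $\deg(p)\le C\Lambda$ at every vertex.*

*Proof.* For almost every $s$, the set $\{t=s\}$ contains no vertex and is transverse to the edges. Apply (2.1) with $\varphi=t$ to the network $V\cap\{t\le s\}$. The new boundary vertices contribute the sum in the statement. The other terms are bounded by $C(L(V)+I(V))$.

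Now let $s$ decrease to $t(p)$. We obtain $\sum\theta_j\max\{dt(\dot\alpha_j(0)),0\}\le C_0\Lambda$, where the sum runs over the edges at $p$. Adding over the time functions gives $4\kappa\deg(p)\le2nC_0\Lambda$. ∎

The second assertion is a local form of the density bound in [Ai, §3].

For the next lemma, a **web** is a finite family of segments and rays in Euclidean space, each with a positive real tension. Members may cross or overlap. At each of its endpoints a member exerts a force, which points along the member and has norm equal to the tension. We require the forces at each point to add up to zero.

**Lemma 3.2.** *Consider a web in $\mathbb R^2$ whose rays have total tension at most $T$. Let $p_1,\dots,p_q$ be distinct points, and let $f_i,f_i'$ be two of the forces at $p_i$. Then*
$$\sum_i|f_i\wedge f_i'|\le2T^2 .$$

*Proof.* Define a locally constant vector field $G$ on the complement of the web by the following rule. On crossing a member, $G$ increases by the tension times the unit normal pointing in the direction of crossing. The forces add up to zero, so the total jump around any point vanishes and $G$ is well defined up to a constant.

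The jumps are normal and positive. Hence $G=\nabla\Phi$ for a convex piecewise affine function $\Phi$.

A large circle crosses only rays, each of them once. So each component of $G$ oscillates by at most $T$ on this circle. Since $\partial_k\Phi$ is monotone along lines parallel to the $k$-th axis, all values of $G$ lie in a square of side $T$.

The subdifferential $\partial\Phi(p_i)$ is the convex hull of the values of $G$ near $p_i$. It contains translates of the vectors $f_i$ and $f_i'$ rotated by a right angle. Its area is therefore at least $\frac12|f_i\wedge f_i'|$.

If $\xi$ is interior to $\partial\Phi(p_i)$, then $p_i$ is the only minimum point of $\Phi-\langle\xi,\cdot\rangle$. So the sets $\partial\Phi(p_i)$ have disjoint interiors, and we conclude by adding their areas. ∎

Define the **spread** of a vertex $p$ by $\operatorname{spr}(p)=\max|u\wedge u'|$, where $(p,u)$ and $(p,u')$ range over the states of the edges leaving $p$.

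**Proposition 3.3.** $\displaystyle\sum_p\operatorname{spr}(p)\le C\Lambda^2.$

*Proof.* Subdivide the edges. Replace each piece $\alpha:[0,\ell]\to B$, of multiplicity $\theta$, by the Euclidean chord with tension $\theta|\alpha(\ell)-\alpha(0)|/\ell$. By the geodesic equation, its two forces differ from $\theta\dot\alpha(0)$ and $-\theta\dot\alpha(\ell)$ by at most $C\theta\ell$.

The norms of the resultant forces at the vertices then add up to at most $2I(V)+CL(V)$. Cancel each non-zero resultant with a ray. This gives a web in $\mathbb R^n$ whose rays have total tension at most $C\Lambda$.

Choose an orthonormal basis such that the projection to each coordinate $2$-plane is injective on the vertices. Projecting members and forces gives plane webs, once we discard the rays that project to points. The norm $|f\wedge f'|$ is at most the sum of the norms of its projections. So Lemma 3.2 gives
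$$\sum_p|f_p\wedge f_p'|\le C\Lambda^2$$
for any choice of two forces at each original vertex $p$.

As the subdivision is refined, these forces converge to the vectors $\theta_j\dot\alpha_j(0)$. The result follows from (a) and $\theta_j\ge1$. ∎

## 4 Almost parallel geodesics

Proposition 3.3 does not bound the number of junctions of very small spread. Here we study the configurations in which they occur. The constant $\delta>0$ below depends only on $B$ and $g$, and will be fixed in the proof of Proposition 4.3.

**Definition 4.1.** Let $t$ be a time function. A **bundle** of $m$ strands is a family of broken geodesics $x_1,\dots,x_m:[t_-,t_+]\to B$, each with finitely many pieces and parametrized by $t$. Strands may coincide along subintervals. We require that their unit tangents $w_i$ and states $z_i=(x_i,u_i)$ satisfy:

(i) $dt(w_i)\ge2\kappa$;

(ii) the set of all states $z_i(s)$, over all $i$ and $s$, has diameter at most $\delta/\sqrt m$;

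(iii) for every $s\in(t_-,t_+)$ and every point $p$,
$$\sum_{i:\,x_i(s)=p}\big(u_i(s+)-u_i(s-)\big)=0 .$$

The junctions of the bundle are the junctions of the associated network that lie in $\{t_-<t<t_+\}$.

Suppose the strands are divided into two groups which do not meet during the interior of some subinterval. Then each group is a bundle on that subinterval. We will find such divisions and argue by induction on $m$.

For an $m$-tuple $a=(a_1,\dots,a_m)$ of Euclidean vectors with mean $\bar a$, put
$$\|a\|^2=\sum_i|a_i-\bar a|^2=\frac1{2m}\sum_{i,j}|a_i-a_j|^2 .$$
This is a seminorm. It satisfies $|a_i-a_j|\le2\|a\|$, and $\|a\|^2\le\sum|a_i-y|^2$ for every vector $y$. Applying one Lipschitz map to all entries multiplies it by at most the Lipschitz constant.

**Lemma 4.2.** *Let $m\ge2$, and let $a:J\to(\mathbb R^n)^m$ be continuous and piecewise $C^1$ on a compact interval. Suppose that*
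$$\|a\|\ge\mu>0,\qquad\int_J\|a'\|\le K\mu .$$
*Then $J$ can be cut into finitely many intervals $J_l$ with the following properties.*

*(i) For each $l$, the indices are divided into two groups, of sizes $j_l$ and $m-j_l$ with $1\le j_l\le m/2$. If $i,i'$ belong to different groups, then $a_i\ne a_{i'}$ throughout $J_l$.*

*(ii) $\sum_lj_l^{-2}\le1+24\sqrt nK$.*

*Proof.* Fix $s\in J$. Some coordinate of $a(s)$ gives a real $m$-tuple $y$ with $\|y\|\ge\mu/\sqrt n$. Relabel so that $y_1\le\dots\le y_m$, and put $j(k)=\min\{k,m-k\}$. Writing $y$ as a constant plus a sum of step functions gives
$$\|y\|\le\sum_{k=1}^{m-1}(y_{k+1}-y_k)\sqrt{j(k)} .$$
Since $2\sum_{j\ge1}j^{-3/2}<6$, there is a $k$ such that
$$y_{k+1}-y_k\ge\frac{\mu}{6\sqrt n\,j(k)^2}.$$
The groups $\{i\le k\}$ and $\{i>k\}$ remain apart as long as the integral of $\|a'\|$ from $s$ is at most $\mu/(24\sqrt n\,j(k)^2)$.

Start at the left endpoint of $J$, take the longest such interval, and repeat. Each interval except the last contributes exactly $\mu/(24\sqrt n\,j_l^2)$ to the integral. Hence the process stops and (ii) holds. ∎

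**Proposition 4.3.** *There are $\delta>0$ and $D$, depending only on $B$ and $g$, such that every bundle of $m$ strands has at most $D^m$ junctions.*

*Proof.* All constants in this proof are independent of $m$ and of $\delta$, once $\delta$ is small. Note that $t_+-t_-\le\delta$.

Along a geodesic parametrized by $t$, the state solves an equation $z'=Z(z)$. The field $Z$ is Lipschitz on the set of states over $2B$ with $dt(w)\ge\kappa$.

Let $t_0$ be a minimum point of $\|x(t)\|$. Put $\rho=\|z(t_0)\|$, so that $\rho\le\delta$ by (ii).

**Claim 1.** *We have $\rho/2\le\|z\|\le2\rho$ and $\|x'\|\le C\rho$.*

By (iii), the sum $\sum u_i$ is continuous in $t$. Hence so is $\|u\|^2=m-|\sum u_i|^2/m$, and therefore so is $\|z\|^2=\|x\|^2+\|u\|^2$. In particular $\rho$ is well defined. Away from finitely many times we have $\|z'\|\le C\|z\|$. The claim follows from Gronwall's inequality.

If $\rho=0$, then all strands coincide with one geodesic and there are no junctions. This covers the case $m=1$. From now on assume $\rho>0$, and put
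$$h=\|x(t_0)\|/\rho,\qquad\tau=t-t_0 .$$
Let $r,\omega,\nu$ be the functions of section 2.2 for the centre $p=\bar x(t_0)$. Write $\omega_i=\omega(x_i)$ and $\nu_i=\nu(x_i)$. We measure how far the strands are from being radial by
$$e=\sum_i|u_i-\nu_i|^2 .$$

**Claim 2.** *For $\tau>0$ with $\tau\ge h$ we have*
$$c\tau\le r(x_i)\le C\tau,\qquad\|x\|\le C\rho\tau,\qquad e\le C\rho^2 .$$

Let $z_*=(x_*,u_*)$ be the state of the geodesic with $z_*(t_0)=(p,\bar u/|\bar u|)$, where $\bar u=\bar u(t_0)$. It stays within $C\delta$ of the states of the bundle, hence in the domain of $Z$. At time $t_0$,
$$\sum|u_i-u_*|^2=2m(1-|\bar u|)\le2m(1-|\bar u|^2)=2\|u\|^2 .$$
The function $\sum|z_i-z_*|^2$ is continuous, again by (iii). So Gronwall's inequality bounds it by $C\rho^2$ at all times. Integrating the equation for $x_i-x_*$ gives
$$\Big(\sum|x_i-x_*|^2\Big)^{1/2}\le h\rho+C\rho\tau\le C\rho\tau .\tag{4.1}$$
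This proves the bound for $\|x\|$.

The geodesic $x_*$ is radial, so $\tau/2\le r(x_*)\le\tau/\kappa$ and $\nu(x_*)=u_*$. For small $\delta$, (4.1) shows that $r$ is comparable to $\tau$ on the whole segment from $x_*$ to $x_i$. By (c), $|\nu_i-u_*|\le C|x_i-x_*|/\tau$. Together with (4.1) and the bound for $\sum|u_i-u_*|^2$, this gives $e\le C\rho^2$.

**Claim 3.** *In the same range, $\sqrt e\le C\rho\,(h/\tau)^{c}$.*

Let $\psi_i$ be the angle between $w_i$ and $\nabla r$, so that $e=2\sum(1-\cos\psi_i)$. Strands through the same point have the same $\nu_i$, so $e$ is continuous by (iii).

By Claim 2 we have $\cos\psi_i\ge0$ when $\delta$ is small. On each geodesic piece, (b) gives
$$(\cos\psi_i)'=\frac{\operatorname{Hess}r(w_i,w_i)}{dt(w_i)}\ge\frac{\sin^2\psi_i}{4r}\ge\frac{2c}{\tau}(1-\cos\psi_i).$$
Thus $\tau^{2c}e$ is non-increasing. If $h>0$, compare with its value at $\tau=h$. If $h=0$, let the initial time tend to $t_0$ and conclude that $e\equiv0$.

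**Claim 4.** *There is a constant $H\ge1$ such that, on the range $\tau>0$, $\tau\ge Hh$,*
$$\|\omega\|\ge c\rho,\qquad\int\|\omega'\|\le C\rho .$$

By (b) and Claim 2, $\|\omega'\|\le C\sqrt e/\tau$. The integral bound follows from Claim 3.

By (c), $\|\nu\|\le C(\|x\|+\|\omega\|)$. Therefore
$$\frac\rho2\le\|x\|+\|u\|\le\|x\|+\sqrt e+\|\nu\|\le C\rho\delta+C\rho H^{-c}+C\|\omega\| .$$
The lower bound follows by taking $H$ large and $\delta$ small. This fixes $\delta$.

We can now divide the strands. On the range $\tau\ge Hh$, apply Lemma 4.2 to $\omega$. (If $h=0$, then $\omega$ is constant and extends to $\tau=0$.) Strands with different values of $\omega$ are at different points. The range $\tau\le-Hh$ is treated in the same way, after replacing $t$ by $-t$.

If $h>0$, the range $|\tau|\le Hh$ remains. There $\|x\|\ge h\rho$ by the choice of $t_0$, and $\int\|x'\|\le CHh\rho$ by Claim 1. So Lemma 4.2 applies to $x$.

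Altogether, $[t_-,t_+]$ is cut into intervals $J_l$ on which the bundle splits into two bundles of $j_l$ and $m-j_l$ strands. We have $\sum j_l^{-2}\le C_1$ for a constant $C_1\ge1$. At most $m$ junctions occur at each cutting time.

Put $D=4C_1$. By induction on $m$, the number of junctions is at most
$$\sum_l\big(2D^{m-j_l}+m\big)\le C_1\max_{1\le j\le m/2}j^2\big(2D^{m-j}+m\big)\le C_1\big(2D^{m-1}+m^3\big)\le D^m .$$
Here we used $j^2\le D^{j-1}$ and $m^3\le2D^{m-1}$, which hold for $D\ge4$ and $m\ge2$. ∎

## 5 The number of junctions

We now cover all but a few junctions of a network by bundles. The number of bundles needed is only polynomial in $\Lambda$.

**Proposition 5.1.** *Every network $V$ contained in the small ball $B$ satisfies*
$$N(V)\le C\big(1+b(V)\big)e^{C(L(V)+I(V))}.$$

*Proof.* Let $\Lambda$ and $C_0$ be as in section 3. Put
$$m_0=\lceil C_0\Lambda/(2\kappa)\rceil,\qquad\varepsilon=c_0\Lambda^{-3/2},$$
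where $c_0$ is a sufficiently small constant. Regard an edge of multiplicity $\theta$ as $\theta$ separate edges. Call a vertex **flat** if it is balanced and its spread is at most $\varepsilon$.

**Claim 1.** *$V$ is a sum of $K\le C(1+b(V))\Lambda^{9/2}$ broken geodesics, which we call arcs, such that the state has total variation at most $\varepsilon$ along each arc. Every vertex that is not flat is an endpoint of an arc.*

Let $p$ be flat, and let $(p,u_0)$ be the state of an edge leaving $p$. Every edge leaving $p$ has $|\langle u,u_0\rangle|\ge1-\varepsilon^2$. Since $\sum\langle u,u_0\rangle=0$, the numbers of positive and of negative terms differ by at most $\varepsilon^2\deg(p)$. This is less than $1$ by Lemma 3.1, so the two numbers are equal.

Pair the positive edges with the negative ones. Doing this at every flat vertex joins the edges into paths. Each path is either closed or ends at vertices that are not flat. When a path goes through $p$, its state jumps by at most $2\operatorname{spr}(p)$. By Lemma 3.1 and Proposition 3.3, the total variation of the state over all paths is at most
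$$CL(V)+\sum_p\deg(p)\operatorname{spr}(p)\le C\Lambda^3 .$$

At most $b(V)+C\Lambda^2/\varepsilon$ vertices are not flat, and each has degree at most $C\Lambda$. This bounds the number of paths with ends. On a closed path, $dt(w)$ takes a value $\ge4\kappa$ and a value $\le0$ for some time function $t$. So its variation is at least $c$, and there are at most $C\Lambda^3$ closed paths.

Open each closed path at a point. Then follow each path and cut it whenever the variation since the previous cut reaches or exceeds $\varepsilon$. A jump at a cut belongs to neither of the adjacent arcs. This makes at most $C\Lambda^3/\varepsilon$ cuts and proves the claim.

Let $E$ be the set of endpoints of the arcs, so that $|E|\le2K$. Call an arc **steep** for $t$ if it can be oriented so that $dt(w)\ge2\kappa$ along it. By Lemma 3.1, applied at nearby levels, each $s$ is interior to the $t$-range of at most $m_0$ steep arcs.

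Let $p\notin E$ be a junction and let $\gamma$ be an arc through $p$. Choose a state $z_0$ of $\gamma$ and a time function $t$ with $dt(w)\ge4\kappa$ at $z_0$. Then $\gamma$ is steep for $t$. In particular, at most $2n\cdot2K\cdot m_0$ such junctions have $t(p)\in t(E)$.

For any other junction $p\notin E$, the value $t(p)$ lies in a bounded component $J$ of $\mathbb R\setminus t(E)$. Call two arcs adjacent if they have a common point in the open slab $t^{-1}(J)$. Let $\mathcal A$ be the set of arcs that can be reached from $\gamma$ by a chain of adjacent arcs.

**Claim 2.** *The arcs of $\mathcal A$, restricted to $t^{-1}(\bar J)$, form a bundle of at most $m_0$ strands, and $p$ is one of its junctions.*

The slab contains no point of $E$. So adjacent arcs meet at a flat vertex or in the interior of an edge. With suitable orientations, their states at that point differ by at most $2\varepsilon$.

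Hence an arc reached in at most $m_0$ steps has all its states within $(3m_0+1)\varepsilon$ of $z_0$. For small $c_0$ such an arc is steep, and so it crosses the whole slab. At most $m_0$ steep arcs do this. Therefore no shortest chain has $m_0$ steps, and the preceding conclusions apply to every arc of $\mathcal A$.

This proves $|\mathcal A|\le m_0$ and condition (i) of Definition 4.1. Condition (ii) holds because $2(3m_0+1)\varepsilon\le\delta/\sqrt{m_0}$ for small $c_0$.

Finally, if a point of the slab lies on an arc of $\mathcal A$, then all arcs through it belong to $\mathcal A$ and none of them ends there. As $V$ is balanced in the slab, this gives (iii). It also shows that $p$ is a junction of the bundle.

For given $t$ and $J$ there are at most $m_0$ such sets $\mathcal A$. By Proposition 4.3,
$$N(V)\le2K+4nKm_0\big(1+D^{m_0}\big).$$
Since $m_0\le C\Lambda$, the result follows. ∎

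We can now answer Question 1.

**Theorem 5.2.** *(i) For every closed Riemannian manifold $(M,g)$ there is a constant $C$ such that every geodesic network $V$ in $M$ satisfies*
$$N(V)\le C\big(1+b(V)\big)e^{C(L(V)+I(V))}.$$
*In particular, a stationary integral $1$-varifold of mass $L$ has at most $Ce^{CL}$ singular points.*

*(ii) There is a constant $C=C(n)$ such that every geodesic network $V$ in $\mathbb R^n$ satisfies*
$$N(V)\le C\big(1+b(V)\big)e^{C\,I(V)}.$$

*Proof.* **(i):** Choose finitely many small balls $B(o,R)$ such that the balls $B(o,R/2)$ cover $M$. For each of them, the coarea inequality and Sard's theorem give a radius $R'\in(R/2,R)$ with the following property. The sphere of radius $R'$ contains no vertex and meets the edges transversally, with total multiplicity at most $2L(V)/R$.

Restricting $V$ to the closed ball of radius $R'$ increases $b$ and $I$ by at most $2L(V)/R$. Apply Proposition 5.1 to these restrictions and add.

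**(ii):** The numbers $N$, $b$ and $I$ are invariant under homotheties. So we may assume that $V$ lies in the unit ball and that $L(V)\le1$. Now apply Proposition 5.1. ∎

**Corollary 5.3.** *(i) If $(M,g)$ is closed and real analytic, then for every $L_0$ only finitely many numbers in $[0,L_0]$ are masses of stationary integral $1$-varifolds.*

*(ii) For $n\ge3$, the set of densities of stationary integral $2$-varifolds in open subsets of $\mathbb R^n$ has finitely many elements in every bounded interval.*

*Proof.* **(i):** Consider stationary networks of length at most $L_0$. Their numbers of junctions are bounded by Theorem 5.2. Their degrees and multiplicities are bounded by Lemma 3.1, applied to the restrictions used above. Their components without junctions are closed geodesics, whose number is bounded in terms of $L_0$ and the injectivity radius. So all these networks are modelled on finitely many weighted graphs, with loops and parallel edges allowed.

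Fix such a graph and orient its edges. A realization consists of a point of $M$ for each vertex, and a unit initial vector and a length $\ell_j\in[0,L_0]$ for each edge. These data are subject to the incidence and balancing equations. The realizations form a compact semianalytic set. Such a set is a finite union of connected analytic submanifolds [BM].

Along a smooth path of realizations, with vertex velocities $\xi$, the first variation formula gives
$$\ell_j'=\langle\dot\alpha_j(\ell_j),\xi_{\rm end}\rangle-\langle\dot\alpha_j(0),\xi_{\rm start}\rangle .$$
This also holds where $\ell_j=0$. By the balancing equations, $\sum\theta_j\ell_j$ is constant along the path. Hence it takes finitely many values.

**(ii):** At a point of density $\Theta>0$ there is a tangent cone, which is stationary and integral. Its link is a stationary integral $1$-varifold in $S^{n-1}$ of mass $2\pi\Theta$ (see [Al, §§5.2, 6.5], and [Ai, §2] for the relation between mass and density). Apply (i) to the round sphere. ∎

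## 6 Networks in the plane

Both examples are obtained by perturbing a configuration in which many edges overlap.

Let $G$ be a finite graph, with some vertices pinned and the others free. A **placement** maps the vertices to $\mathbb R^2$, with adjacent vertices going to distinct points, and the edges to straight segments. Write $\ell_{PQ}$ for the length of the edge $PQ$ and $n_{PQ}$ for a unit normal to it.

A placement is an **equilibrium** if the unit vectors along the edges add up to zero at every free vertex. It is **rigid** if the Hessian of total length,
$$\sum_{PQ}\langle n_{PQ},\xi_Q-\xi_P\rangle^2/\ell_{PQ},$$
is positive definite on the displacements $\xi$ that vanish at the pinned vertices.

Suppose that we move the pinned vertices of a rigid equilibrium smoothly with a parameter $\varepsilon$. The implicit function theorem gives a smooth family of rigid equilibria for small $\varepsilon$. Its initial velocity $\xi$ is the unique solution, with the given pinned values, of
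$$\sum_{Q\sim P}\frac{\langle n_{PQ},\xi_Q-\xi_P\rangle}{\ell_{PQ}}\,n_{PQ}=0\qquad\text{at every free vertex }P.\tag{6.1}$$

We call a placement **simple** if any two edges are disjoint, or are not parallel, or meet only at a common vertex of $G$. This condition is open and affinely invariant. It implies that the associated network has multiplicity one. Coordinates in the plane are denoted by $(X,Y)$.

### 6.1 Exponentially many junctions

**Lemma 6.1.** *Suppose that a simple rigid equilibrium has no vertex on the $X$-axis and crosses it at $k\ge1$ or more distinct points. Then there is another one with no vertex on the $X$-axis, which*

*(i) crosses the $X$-axis at $2k+1$ or more distinct points;*

*(ii) has six more ends of edges at pinned vertices;*

*(iii) has $k$ distinct free vertices with six edges each.*

*Proof.* Choose crossing points $P_i=(t_i,0)$ with $t_1<\dots<t_k$. At each $P_i$ subdivide one edge by a new free vertex. Add four pinned vertices $P_i=(t_i,0)$, where $t_{-1}<t_0<t_1$ and $t_k<t_{k+1}<t_{k+2}$. Add the edges
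$$P_iP_{i+1}\quad(0\le i\le k),\qquad P_iP_{i+2}\quad(-1\le i\le k),$$
which we call short and long respectively. This creates six pinned ends. Each new free vertex has two new edges on either side, so we still have an equilibrium.

This equilibrium is rigid. Indeed, let $\xi$ be in the kernel of the Hessian. Its normal component is constant along each old edge, so $\xi$ vanishes at the old vertices, and $\xi_{P_i}$ is parallel to the old edge through $P_i$. The new edges show that $\xi_{P_i}$ is also horizontal. Hence $\xi=0$.

Put $y_{-1}=-1$ and $y_0=1$. For $0\le i\le k+1$, define $y_{i+1}$ by requiring that the segment from $(t_{i-1},y_{i-1})$ to $(t_{i+1},y_{i+1})$ pass through $(t_i,-2y_i)$. With $a_i=(-1)^iy_i$ this reads
$$2a_i=(1-\lambda_i)a_{i-1}+\lambda_ia_{i+1},\qquad 0<\lambda_i<1 .$$
By induction $a_{i+1}\ge a_i>0$. So the signs of the $y_i$ alternate.

Consider the **model** placement $P_i\mapsto(t_i,y_i)$ of the new edges. Three of them lie over each interval $[t_i,t_{i+1}]$ with $0\le i\le k$. Their heights add up to zero at both ends of the interval, so their slopes add up to zero. Comparing two consecutive intervals gives
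$$\sum_{l=i\pm1,\,i\pm2}\frac{y_l-y_i}{|t_l-t_i|}=0\qquad(1\le i\le k).\tag{6.2}$$

The model is simple. The long edges form two graphs, on opposite sides of the axis, and the short edges form a third graph. A short and a long edge over the same interval have a common vertex at one end and different heights at the other.

Now move the four new pinned vertices to $(t_i,\varepsilon y_i)$. Let $\xi$ vanish at the old vertices. For $1\le i\le k$, let $\xi_{P_i}$ be the vector parallel to the old edge with vertical component $y_i$. By (6.2), this field solves (6.1). Hence the perturbed equilibrium has
$$P_i(\varepsilon)=\big(t_i+O(\varepsilon),\ \varepsilon y_i+O(\varepsilon^2)\big).$$

After dividing $Y$ by $\varepsilon$, the new edges converge to the model. Each old edge is either disjoint from the axis or transverse to it. So the placement is simple for small $\varepsilon>0$, and it has no vertex on the axis.

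It crosses the axis near each of $t_1,\dots,t_k$. It also crosses it on each of the $k+1$ short edges, at a point which converges to an interior point of $(t_i,t_{i+1})$. ∎

**Theorem 6.2.** *For every $j\ge1$ there is a plane network of multiplicity one with $6j+2$ boundary vertices, each of degree one, and at least $2^j-1$ junctions.*

*Proof.* Start with one edge that crosses the $X$-axis and has both ends pinned. Apply Lemma 6.1 successively with $k=1,3,\dots,2^j-1$. Then shorten the edges slightly at each pinned end, so that every new endpoint lies on no other edge.

These $6j+2$ endpoints are the boundary vertices of the associated network. The free vertices added in the last step are junctions. ∎

*Remark.* Consider the largest number of junctions of a network in $\mathbb R^n$ with at most $b$ boundary vertices, all of degree one. By Theorems 5.2 and 6.2, it lies between $e^{cb}$ and $e^{Cb}$ for large $b$. In particular there is no polynomial bound.

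### 6.2 Four boundary vertices

We will use Torricelli's construction. Let $zPQ$ be a triangle whose angles are less than $120^\circ$. Let $E$ be the apex of the equilateral triangle erected on $PQ$, on the side opposite to $z$. The segment $zE$ meets the circle through $P,Q,E$ at a second point $S$, the Fermat point, which is interior to $zPQ$. The segments $Sz$, $SP$, $SQ$ meet at $120^\circ$. So an edge $zE$ can be replaced by these three segments without changing the force at $z$.

Put $d=1+\sqrt3$, and for $0<x<1$ put
$$\ell_1=\sqrt{1+(1-x)^2},\qquad\ell_2=\sqrt{x^2+d^2},\qquad W=\frac1{d-x}+\frac{2(1-x)^2}{\ell_1^3},$$
$$h=W+\frac{2x^2}{\ell_2^3},\qquad\phi=W-\frac{2\sqrt3\,d\,x}{\ell_2^3}.$$
The next lemma is a computation, which we postpone to the Appendix.

**Lemma 6.3.** *There is $x\in(0.25,0.27)$ such that*
$$\frac{1-x}{\ell_1}-\frac x{\ell_2}=\frac12\qquad\text{and}\qquad d\cdot\phi>2+xh .$$

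**Theorem 6.4.** *For every $k$ there is a plane network of multiplicity one with exactly four boundary vertices and at least $k$ junctions.*

*Proof.* We may assume that $k$ is even. Take $x$ from Lemma 6.3. Pin the corners $(\pm1,\pm1)$ of a square, and the apexes $(\pm d,0)$, $(0,\pm d)$ of the equilateral triangles erected outwards on its sides.

Take free vertices $z_1,\dots,z_k$, with $z_j$ placed at $(x,0)$ for odd $j$ and at $(-x,0)$ for even $j$. Let $z_0$ be the left apex and $z_{k+1}$ the right apex. Write $X_j$ for the abscissa of $z_j$. The edges are:

* those of the path $z_0z_1\cdots z_{k+1}$;
* five legs from each odd free $z_j$, to the two right corners and to the right, top and bottom apexes;
* five legs from each even free $z_j$, to the two left corners and to the left, top and bottom apexes.

At an odd free vertex the path exerts the force $(-2,0)$. The legs exert the force $\big(1+2(1-x)/\ell_1-2x/\ell_2,\ 0\big)=(2,0)$. By symmetry we have an equilibrium. It is rigid, because every free vertex has two legs that are not parallel.

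Now apply the shear $(X,Y)\mapsto(X,Y+\varepsilon X)$ to the corners, and move the apexes so that the four triangles remain equilateral. The right corners and the right apex have velocity $(0,1)$. The top apex has velocity $(-\sqrt3,0)$. Opposite points have opposite velocities.

**Claim 1.** *There are numbers $\lambda$ and $\eta_0>\eta_1>\dots>\eta_{k+1}$ such that the perturbed equilibrium satisfies*
$$z_j(\varepsilon)=\big(X_j,\ \varepsilon(\lambda X_j+\eta_j)\big)+O(\varepsilon^2).$$

At an odd free vertex, the legs have unit normals $(0,1)$, $(\mp1,1-x)/\ell_1$ and $(\pm d,x)/\ell_2$. Their lengths are $d-x$, $\ell_1$ and $\ell_2$. We insert these in (6.1), and argue symmetrically at the even vertices. The horizontal equation says that $z_j$ has zero horizontal velocity. With $s_j=|X_{j+1}-X_j|$, the equation for the vertical velocities $y_j$ is
$$\frac{y_{j-1}-y_j}{s_{j-1}}+\frac{y_{j+1}-y_j}{s_j}=hy_j+(-1)^j\phi\qquad(1\le j\le k),$$
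where $y_0=-1$ and $y_{k+1}=1$.

Put $\lambda=\phi/(2+xh)$, $\eta_j=y_j-\lambda X_j$ and $q_j=(\eta_j-\eta_{j+1})/s_j$. The system becomes
$$q_{j-1}=q_j+h\eta_j,\qquad\eta_0=-\eta_{k+1}=\lambda d-1 .$$
By Lemma 6.3, $\eta_0>0$. By uniqueness, $\eta_{k+1-j}=-\eta_j$, so $q_{k/2}$ has the sign of $\eta_{k/2}$.

If $\eta_{k/2}\le0$, then descending induction gives $q_j\le0$ and $\eta_j\le0$ for all $j\le k/2$. This is false for $j=0$. So $\eta_{k/2}>0$, and the same induction gives $q_j>0$ for $j\le k/2$. Since $q_{k-j}=q_j$, the claim follows.

Next, replace every edge that ends at an apex by the three segments of Torricelli's construction. This is possible for small $\varepsilon$. Indeed, at $\varepsilon=0$ the largest angle of the triangles involved is $2\arctan\frac1{1-x}<108^\circ$.

The resulting network lies in a parallelogram. It is balanced everywhere except at the four corners, and $z_1,\dots,z_k$ are distinct junctions.

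**Claim 2.** *For small $\varepsilon>0$, no two of its segments overlap.*

Put $\alpha=\arctan\frac1{1-x}\in(53^\circ,54^\circ)$ and $\beta=\arctan\frac xd\in(5^\circ,6^\circ)$. At $\varepsilon=0$, each segment lies on the $X$-axis or on one of the following lines:

* four lines from $(\pm x,0)$ to the corners, with inclinations $\pm\alpha$;
* four lines from $(\pm x,0)$ to the top and bottom apexes, with inclinations $90^\circ\pm\beta$;
* twelve lines from Fermat points to corners, with inclinations $\pm60^\circ$ and $\pm(30^\circ\pm\beta)$.

Each of these ten inclinations belongs to two lines, which are symmetric about the origin and do not pass through it. So all the lines are distinct. We only need to compare segments that converge to the same line.

For the $X$-axis, apply the map $(X,Y)\mapsto(X,Y/\varepsilon-\lambda X)$, after which $z_j$ converges to $(X_j,\eta_j)$. In the limit the path descends strictly, so its edges meet only at common vertices. The legs to $z_{k+1}$ lie on distinct lines through $z_{k+1}$. The edge $z_kz_{k+1}$ lies on yet another line, since it passes below all the odd free vertices. A leg from $z_j$ to $z_{k+1}$ lies in $\{X\ge x\}$, and meets the other edges of the path only at $z_j$. The left side is symmetric. So the limit placement of these edges is simple, and they do not overlap for small $\varepsilon$.

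Two free vertices of the same parity differ by $\varepsilon(0,\eta_j-\eta_{j'})+O(\varepsilon^2)$, and no leg is vertical. Hence their legs to a given corner, or to the top or bottom apex, lie on distinct lines.

Finally, we have seen that the edges to any given apex lie on distinct lines. Their Fermat points are therefore distinct points of one circle, which passes through the two adjacent corners. The chords from these points to a given corner do not overlap.

This proves the claim, so the network has multiplicity one. ∎

*Remark.* The number four is optimal by [P1]. The theorem also shows that the total imbalance cannot be omitted from Theorem 5.2(ii), even for multiplicity one.

## 7 Further Problems

The examples of Theorem 6.2 have boundary. We do not know whether exponential growth occurs for stationary networks in a fixed closed manifold, such as the round $2$-sphere or a flat torus. The added edges in Lemma 6.1 spread further apart at every step along the axis, so the construction does not close up along a closed geodesic.

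In the plane one can ask for the exact exponential rate. Theorem 6.2 gives the base $2^{1/6}$ per boundary vertex, and our upper bound is much larger.

The networks of Theorem 6.4 have corners that depend on $k$. It would be interesting to know which fixed quadrilaterals bound networks of multiplicity one with arbitrarily many junctions.

## Appendix A

*Proof of Lemma 6.3.* The function $(1-x)/\ell_1-x/\ell_2$ is greater than $0.6-0.092>\frac12$ at $x=0.25$. It is less than $0.59-0.098<\frac12$ at $x=0.27$. So it equals $\frac12$ at some $x$ in between.

For this $x$ we have
$$d\cdot\phi-xh=1+(d-x)\frac{2(1-x)^2}{\ell_1^3}-\frac{2x(\sqrt3\,d^2+x^2)}{\ell_2^3}.$$
The function $2s^2(1+s^2)^{-3/2}$ increases on $[0,1]$ and is greater than $0.56$ at $s=0.73$. Since $d-x>2.46$, the second term is greater than $1.37$. The last fraction is at most $2\sqrt3\,x/d<0.35$. Hence $d\cdot\phi-xh>2.02$. ∎
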